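\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pol}{\mathbb{P}_2}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\uu}{\underline{u}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Characterization of the linearly stable periodic waves of the generalized Korteweg--de Vries equations}
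\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which periodic traveling waves of the generalized Korteweg--de Vries equations are linearly stable on the line, for every smooth nonlinearity and every amplitude. The answer is given by the sign of an explicit binary quartic form. A wave is spectrally stable if and only if this form is nonnegative. It is dispersively spectrally stable, or equivalently boundedly stable in the space-modulated sense, if and only if the form is positive definite, and then perturbations decay as $|t|^{-1/3}$. This extends to all waves the small-amplitude theorem of Audiard, Rodrigues and Sun. The stable waves include all those of a nonlinear flux $f$ with $f'''\leq0$ and all long waves near a solitary wave that satisfies the slope condition.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Outline}

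We study the effect of localized perturbations, at the linearized level, on periodic traveling waves of the generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
\p_tu+\p_x(\p_x^2u+f(u))=0\,,\qquad x\in\R\,,
\end{equation}
where $f$ is an arbitrary smooth function. Such a wave is a solution $(t,x)\mapsto\uu(x-ct)$ with $\uu$ periodic and not constant.

For the Korteweg--de Vries equation, spectral stability of all periodic waves was derived from integrability by Bottman and Deconinck \cite{BD}; see \cite{DN,CP} for the modified equations. Rodrigues \cite{R} then proved bounded linear stability in a space-modulated sense. He also proved dispersive decay and modulation asymptotics, under non-degeneracy conditions on spectral curves, called (A$_0$) and (A), that he checked numerically. Recently Bukieda and de Rijk \cite{BdR} have obtained nonlinear modulational stability of the same waves by using a higher conserved quantity of the integrable hierarchy.

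For general $f$, Audiard, Rodrigues and Sun \cite{ARS} isolated a property, dispersive spectral stability, which implies boundedness and decay for the linearized flow. They proved that it holds for waves of sufficiently small amplitude with positive Benjamin--Feir index, strengthening a result of Haragus and Kapitula \cite{HK}. At arbitrary amplitude two finite-dimensional tests are available, both expressed with the Hessian of the action. One detects side-band instabilities \cite{BJ,BNR} and the other concerns co-periodic perturbations \cite{BJK,BMR1}. They have been evaluated in the small-amplitude and solitary-wave limits in \cite{BMR2,BMR3}. They deal only with Floquet exponents near zero, and leave room for unstable spectrum elsewhere. Bronski, Hur and Marangell \cite{BHM} introduced an index that locates such spectrum when it leaves the imaginary axis, and computed it numerically on examples.

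We prove that for \eqref{gkdv} the two tests decide stability for all Floquet exponents, and that together they amount to the sign of one quartic form. When this sign is strict, all the non-degeneracy conditions on spectral curves hold as well.

\subsection*{Main results}

Fix a wave with speed $c$ and fundamental period $X$, and let $[u_-,u_+]$ be the range of $\uu$. If $F'=f$, there are constants $\mu,\nu$ such that
\[
(\uu')^2=p(\uu)\,,\qquad p(u):=2\mu+2\nu u+cu^2-2F(u)\,.
\]
The zeros $u_\pm$ of $p$ are simple. Hence
\[
p=p_0\,h\,,\qquad p_0(u):=(u-u_-)(u_+-u)\,,
\]
with $h$ smooth and positive on $[u_-,u_+]$. With $r:=(u_+-u_-)/2$ we define the binary quartic form
\begin{equation}\label{def-Q}
\cQ(\alpha,\beta):=\frac{2}{r^2}\int_{u_-}^{u_+}\p_u^2\left(\frac{(\alpha+\beta u)^4}{h(u)^{3/2}}\right)\sqrt{p_0(u)}\dd u\,.
\end{equation}
In terms of the action $\Theta(\mu,\nu,c):=2\int_{u_-}^{u_+}\sqrt{p}\dd u$ one has, by Lemma~\ref{l:var} below,
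\[
\cQ(\alpha,\beta)=\Theta_{\mu\mu}\,\alpha^4+4\,\Theta_{\mu\nu}\,\alpha^3\beta+6\,\Theta_{\nu\nu}\,\alpha^2\beta^2+8\,\Theta_{\nu c}\,\alpha\beta^3+4\,\Theta_{cc}\,\beta^4\,.
\]
We also introduce
\[
A:=S^{-1}\,\nabla^2\Theta\,,\qquad S:=\begin{pmatrix}0&0&1\\0&-1&0\\1&0&0\end{pmatrix}.
\]
When $A$ is invertible, the reciprocals of its eigenvalues are, up to an affine change, the characteristic velocities of Whitham's modulation system \cite{BNR}.

In the co-moving frame the linearized equation is $\p_tv=\cL v$, with $\cL:=-\p_x(\p_x^2+f'(\uu)-c)$. The wave is \emph{spectrally stable} if the spectrum of $\cL$ on $L^2(\R)$ is contained in $i\R$. This spectrum is made of curves parameterized by the Floquet exponent $\xi$, and multiplicities are counted at fixed $\xi$. Following \cite{ARS}, a spectrally stable wave is called \emph{dispersively spectrally stable} if in addition
\begin{itemize}
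\item every nonzero eigenvalue is simple, and the curve $\lambda(\xi)$ through it satisfies $\lambda''\neq0$ there;
\item $0$ is an eigenvalue only for $\xi=0$, it is triple, and the three curves through it have distinct first derivatives and nonzero third derivatives at $\xi=0$.
\end{itemize}

\begin{thm}[Spectral stability]\label{thm1}
Consider any periodic wave of \eqref{gkdv}.
\begin{enumerate}
\item The wave is spectrally stable if and only if $\cQ\geq0$ on $\R^2$. This holds if and only if $\nabla^2\Theta$ has two positive eigenvalues and a negative one, and the eigenvalues of $A$ are real.
\item The wave is dispersively spectrally stable if and only if $\cQ$ is positive definite. This holds if and only if $\cQ\geq0$ and the eigenvalues of $A$ are distinct.
\end{enumerate}
\end{thm}

Let $(S_\cL(t))_{t\in\R}$ be the group generated by $\cL$. As in \cite{R,ARS}, perturbations are measured up to a slowly varying phase shift, by
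\[
N_{\mathcal X}(v):=\inf\big\{\|w\|_{\mathcal X}+\|\p_x\psi\|_{\mathcal X}\ :\ v=w+\psi\,\uu'\big\}\,.
\]

\begin{thm}[Linear stability]\label{thm2}
Consider any periodic wave of \eqref{gkdv} and any $s\in\R$. There is a constant $C$ such that
\begin{equation}\label{bounded}
N_{H^s(\R)}(S_\cL(t)v_0)\leq C\,N_{H^s(\R)}(v_0)\qquad\text{for all $t$ and $v_0$}
\end{equation}
if and only if $\cQ$ is positive definite. In this case there is also a constant $C'$ such that
\begin{equation}\label{decay}
N_{L^\infty(\R)}(S_\cL(t)v_0)\leq C'(1+|t|)^{-1/3}\,N_{L^1(\R)\cap H^1(\R)}(v_0)\qquad\text{for all $t$ and $v_0$}\,.
\end{equation}
\end{thm}

The passage from dispersive spectral stability to \eqref{bounded} and \eqref{decay} is the theorem of \cite{ARS}, built on \cite{R}, and we use it as it stands. Our contributions are Theorem~\ref{thm1} and the converse part of Theorem~\ref{thm2}. We make no claim on nonlinear stability.

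The sign of $\cQ$ can often be found without evaluating any integral.

\begin{cor}\label{cor}
\begin{enumerate}
\item If $\sqrt h$ is concave and not affine on $[u_-,u_+]$, then $\cQ$ is positive definite. This is the case if $f'''\leq0$ on $[u_-,u_+]$ and $f$ is not affine there. It is also the case if $p$ is a polynomial of degree three or four with real simple roots.
\item Let $f'(u_0)>c_0$ and $\Delta_{BF}:=f''(u_0)^2-3f'''(u_0)(f'(u_0)-c_0)$. For waves with $(\uu,c)$ close enough to $(u_0,c_0)$, $\cQ$ is positive definite if $\Delta_{BF}>0$, and takes negative values if $\Delta_{BF}<0$.
\item Let $(U_c)$ be a family of solitary waves with endstate $u_*$, defined for speeds $c$ near some $c_*>f'(u_*)$. Let $u^*$ be the extreme value of $U_{c_*}$ and
\[
K:=\frac{\mathrm d}{\mathrm dc}\Big|_{c=c_*}\int_\R(U_c-u_*)^2\dd x\,.
\]
For periodic waves with speed close enough to $c_*$ and extreme values close enough to $u_*$ and $u^*$, $\cQ$ is positive definite if $K>0$, and takes negative values if $K<0$.
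\end{enumerate}
\end{cor}

By the first item, every periodic wave is linearly asymptotically stable when $f(u)=-u^{2n+1}$, $n\geq1$, and when $f(u)=au^2-bu^3$ with $b\geq0$, $(a,b)\neq(0,0)$. In particular conditions (A$_0$) and (A) of \cite{R} hold for all cnoidal waves. The second item gives back \cite[Theorem~1.1]{ARS}. The stable half of the third item is a converse to Gardner's principle \cite{G2} that long waves inherit the instability of the limiting solitary wave. It applies to $f(u)=u^m$, $u_*=0$, when $m=2,3,4$.

The proof of Theorem~\ref{thm1} counts the complex $\lambda$ at which a Floquet exponent has a prescribed real derivative with respect to $\lambda$. Their total number is known from large-$\lambda$ asymptotics. We show that, when $\cQ$ is positive definite, all of them but at most one pair $\pm\lambda$ lie on the \emph{real} axis, where they are produced by oscillations of the multipliers. What remains is too little to allow a collision of eigenvalues or an inflection point away from the origin. Exhausting the zeros of a differential on real ovals is a classical device for periodic operators \cite{Kr} and for Harnack curves \cite{Mi}. Counting zeros of the discriminant of a third-order operator, and the reduction to a Hill-type discriminant, go back to McKean \cite{McK} and to Badanin and Korotyaev \cite{BK1,BK2}. The functions whose zeros we count form a one-parameter deformation of the index of \cite{BHM}.

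\medskip

Section~\ref{s:pre} contains the algebraic and asymptotic preliminaries. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{s:spec} and~\ref{s:lin}, and Corollary~\ref{cor} in Appendix~\ref{s:sign}.

\section{Preliminaries}\label{s:pre}

\subsection*{Wave profiles and the action}

We translate the profile so that $\uu(0)=u_-$. Then $\uu$ is even and $\uu(X/2)=u_+$. We set
\[
\phi:=\uu'\,,\qquad q:=f'(\uu)-c=-\tfrac12p''(\uu)\,,\qquad H:=-\p_x^2-q\,,
\]
so that $\cL=\p_xH$ and $H\phi=0$. The zeros of $\phi$ are the points of $\frac X2\Z$, and they are simple. All these objects are determined by $h$, and every smooth positive $h$ on $[u_-,u_+]$ arises from some $f$.

Let $\sS:=C^\infty([u_-,u_+];\R)$ and let $\Pol\subset\sS$ be the space of polynomials of degree at most two. For $g\in\sS$ we let $\ell(g)$ be the Hadamard finite part of $-2\int_{u_-}^{u_+}gp^{-3/2}$. This means that
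\begin{equation}\label{fp}
\ell(g)=-2\int_{u_-}^{u_+}R\qquad\text{whenever}\qquad g\,p^{-3/2}=(E/\sqrt p)'+R\,,\quad E\in\sS\,,\ R\in L^1\,.
\end{equation}
There is no ambiguity: if $(E/\sqrt p)'$ is integrable, then $E(u_\pm)=0$ and its integral is zero. Since $(\sqrt{p_0})''=-r^2p_0^{-3/2}$, with $\gamma:=gh^{-3/2}$ one may take
\begin{equation}\label{Eg}
E=E_g:=r^{-2}\sqrt h\,\big(\gamma'p_0-\tfrac12\gamma p_0'\big)\,,\qquad R=-r^{-2}\gamma''\sqrt{p_0}\,.
\end{equation}
Therefore $\cQ(\alpha,\beta)=\ell((\alpha+\beta u)^4)$. On the other hand, taking $E=0$ gives
\begin{equation}\label{neg}
\ell(g)=-2\int_{u_-}^{u_+}g\,p^{-3/2}\dd u\qquad\text{if }g(u_-)=g(u_+)=0\,.
\end{equation}
We set $\cB(Y_1,Y_2):=\ell(Y_1Y_2)$ for $Y_1,Y_2\in\sS$.

Two consequences of \eqref{def-Q} will be used repeatedly. First, $\cQ$ is linear in $h^{-3/2}$. Second, with $l:=\alpha+\beta u$ and $w:=\sqrt h$,
\begin{equation}\label{concave}
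\big(l^4h^{-3/2}\big)''=12\,l^2w^{-5}(l'w-lw')^2-3\,l^4w^{-4}w''\,.
\end{equation}
Thus $\cQ\geq0$ if $\sqrt h$ is concave, and $\cQ$ is positive definite if moreover $\sqrt h$ is not affine.

\begin{lem}\label{l:var}
For each $Y\in\sS$ there is a unique smooth even function $v_Y$ on $\R$ such that $\phi v_Y'-\phi'v_Y=Y(\uu)$. It satisfies, for all $g\in\sS$,
\begin{gather}
v_Y''+qv_Y=Y'(\uu)\,,\qquad v_Y(\,\cdot+X)=v_Y-\ell(Y)\,\phi\,,\label{vY}\\
\ell(gY)=\int_0^Xg'(\uu)\,v_Y\dd x+g(u_-)\,\ell(Y)\,.\label{ibp}
\end{gather}
Every smooth, real, even, $X$-periodic function is of the form $v_Y$. The matrix of $\cB|_{\Pol}$ in the basis $(1,u,u^2/2)$ is $\nabla^2\Theta$.
\end{lem}

\begin{proof}
Uniqueness holds because $\phi$ is odd. Let $\eta:=r^{-2}\big((Yh^{-3/2})''p_0\sqrt h\big)(\uu)$, so that $\int_0^X\eta=\ell(Y)$. By \eqref{fp} and \eqref{Eg}, $v_Y:=E_Y(\uu)-\phi\int_0^x\eta$ is a solution. This formula gives the second identity in \eqref{vY}, and the first one follows by differentiating the equation.

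The even function $g(\uu)v_Y-v_{gY}$ vanishes at the zeros of $\phi$. Its quotient by $\phi$ is therefore smooth and odd, and has derivative $g'(\uu)v_Y$. Hence $g(\uu)v_Y-v_{gY}=\phi\int_0^xg'(\uu)v_Y$. Differentiating at $x=X$ and using \eqref{vY} yields \eqref{ibp}.

If $v$ is smooth, even and periodic, then $\phi v'-\phi'v$ is even about $0$ and about $X/2$. These are non-degenerate critical points of $\uu$, so $\phi v'-\phi'v$ is a smooth function of $\uu$, by Whitney's theorem on even functions.

Finally, a variation $(\dot\mu,\dot\nu,\dot c)$ of the parameters changes $p$ by $2Y$, with $Y=\dot\mu+\dot\nu u+\dot cu^2/2$. It changes the even profile by $v_Y$, and hence the period by $\ell(Y)$. The derivative of $\Theta$ in the direction $g\in\Pol$ is $\int_0^Xg(\uu)\dd x$, and the derivative of the latter in the direction $Y$ is the right-hand side of \eqref{ibp}.
\end{proof}

\subsection*{The quartic form and the modulation matrix}

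We regard $S$ as the bilinear form $S(Y_1,Y_2)=Y_1Y_2''-Y_1'Y_2'+Y_1''Y_2$ on $\Pol$, and $A$ as the endomorphism of $\Pol$ defined by $S(AY_1,Y_2)=\cB(Y_1,Y_2)$. Since $S(Y,\frac12(\cdot-t)^2)=Y(t)$,
\begin{equation}\label{def-A}
(AY)(t)=\tfrac12\,\ell\big((\cdot-t)^2\,Y\big)\,.
\end{equation}
Signature $(2,1)$ means two positive directions and a negative one.

\begin{lem}\label{l:alg}
\begin{enumerate}
\item If $\cQ\geq0$, then $\cB|_{\Pol}$ has signature $(2,1)$.
\item If $\cQ$ is positive definite, then $A$ has real eigenvalues $\sigma_1<0<\sigma_2<\sigma_3$.
\item If $\cQ\geq0$ is not definite, then the eigenvalues of $A$ are $\sigma,\sigma,-2\sigma$ for some $\sigma>0$, and $\ker(A-\sigma)$ is a line.
\item If $\cB|_{\Pol}$ has signature $(2,1)$ and the eigenvalues of $A$ are real, then $\cQ\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $m_j:=-\ell\big((u-u_-)^j(u_+-u)^{4-j}\big)$ for $0\leq j\leq4$. After a linear change of variables, $\cQ=-\sum_j\binom4jm_j\alpha^{4-j}\beta^j$. By \eqref{neg} and the Cauchy--Schwarz inequality,
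\begin{equation}\label{moments}
m_1,\,m_2,\,m_3>0\,,\qquad m_2^2<m_1m_3\,.
\end{equation}
It follows that \emph{$\cQ$ is not a product of four real linear forms}. Indeed, by Rolle's theorem $\p_\alpha\p_\beta\cQ=-12(m_1\alpha^2+2m_2\alpha\beta+m_3\beta^2)$ would otherwise have real roots.

In the basis $((u_+-u)^2,p_0,(u-u_-)^2)$ the matrix of $-\cB$ is $(m_{i+j})_{0\leq i,j\leq2}$, and that of $S$ is antidiagonal with entries $4r^2(2,-1,2)$. Hence, with $\gamma=4r^2\sigma$,
\[
\det(\sigma S-\cB)=4\gamma^3-I\gamma+J\,,
\]
where
\[
I:=m_0m_4-4m_1m_3+3m_2^2\,,\qquad J:=m_0m_2m_4+2m_1m_2m_3-m_0m_3^2-m_4m_1^2-m_2^3\,.
\]
These are the two classical invariants of a quartic. The discriminant of this cubic and the discriminant of $\cQ$ are both positive multiples of $I^3-27J^2$.

Assume $\cQ\geq0$. Then $m_0,m_4\leq0$, and \eqref{moments} gives $J>0$. The matrix $(m_{i+j})$ has positive determinant and is not positive definite, which proves (1). Moreover the eigenvalues of $A$ have zero sum and negative product.

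If $\cQ$ is positive definite, it has two pairs of non-real roots. The pairs are distinct, since the square of a definite quadratic form would have $m_2<0$. So the discriminant is positive, and (2) follows.

If $\cQ\geq0$ is not definite, it has a multiple real root. The discriminant vanishes, so the eigenvalues are as claimed in (3). If $\ker(A-\sigma)$ were a plane, $\cB-\sigma S$ would have rank one. As $S(l^2,l^2)=0$ for affine $l$, $\cQ$ would be the square of a real quadratic form. This form has a real root, so $\cQ$ would split over $\R$, which is excluded.

We turn to (4). If $\cQ$ changes sign then, since it does not split, it has two simple real roots and two non-real ones. The discriminant is negative and $A$ has non-real eigenvalues. It remains to exclude that $\cQ\leq0$. The set $\{Y\in\Pol\setminus\{0\}:\cB(Y,Y)\leq0\}$ has two components, which are convex cones, and $\cB(Y_1,Y_2)\leq0$ when $Y_1$ and $Y_2$ lie in the same one. If $\cQ\leq0$, the connected set of squares of nonzero affine functions lies in one component. So do their sums, that is, all nonzero $Y\in\Pol$ that are nonnegative on $\R$. For every $Y\in\Pol$, $Y^2$ is a product of two nonnegative elements of $\Pol$. Thus $\cB(Y,Y)=\ell(Y^2)\leq0$ for all $Y\in\Pol$, a contradiction.
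\end{proof}

\subsection*{Floquet multipliers}

Rescaling $x$ multiplies $p$, $\cL$ and $\ell$ by positive constants. From now on, except in the appendix, we assume that $X=1$. The eigenvalue equation is
\begin{equation}\label{ode}
(v''+qv)'+\lambda v=0\,.
\end{equation}
Its monodromy $M(\lambda):v\mapsto v(\cdot+1)$, written in terms of Cauchy data at $0$, is entire in $\lambda$ and has determinant one. The eigenvalues $z_j$ of $M(\lambda)$ are the multipliers. Since $q$ is real and even, the multipliers at $\bar\lambda$ are the $\bar z_j$ and those at $-\lambda$ are the $1/z_j$. With $a:=\operatorname{tr}M$ we thus have
\[
D(\lambda,z):=\det(z-M(\lambda))=z^3-a(\lambda)z^2+a(-\lambda)z-1\,.
\]
The discriminant $\rho(\lambda):=\prod_{i<j}(z_i-z_j)^2$ is entire and even.

Let $L_\xi$ denote $\cL$ acting on functions such that $v(\cdot+1)=e^{i\xi}v$. We use the following standard facts \cite{G1}. The spectrum of $\cL$ is the union over $\xi\in\R/2\pi\Z$ of the spectra of the $L_\xi$. These are discrete, and the eigenvalues of $L_\xi$, counted with algebraic multiplicity, are the zeros of $D(\cdot,e^{i\xi})$. By the above symmetries they are invariant under $\lambda\mapsto-\bar\lambda$.

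\subsection*{Small and large spectral parameters}

The expansion of $D$ at the origin is known \cite{BJ,BNR}. We need a version that includes eigenvectors.

\begin{lem}\label{l:low}
There are solutions $V_Y(\lambda)$ of \eqref{ode}, linear in the complex polynomial $Y\in\Pol\otimes\C$, and an entire family $\widetilde M(\lambda)$ of endomorphisms of $\Pol\otimes\C$, with the following properties. For $\lambda\neq0$ the map $Y\mapsto V_Y(\lambda)$ is an isomorphism onto the space of solutions, and it conjugates $\widetilde M(\lambda)$ to $M(\lambda)$. As $\lambda\to0$,
\[
V_Y(\lambda)=-Y''\phi+\lambda v_Y+\cO(\lambda^2)\ \text{ in every }C^m([0,1])\,,\qquad \widetilde M(\lambda)=\mathrm{Id}+\lambda A+\cO(\lambda^2)\,.
\]
\end{lem}

\begin{proof}
By \eqref{vY}, $-Y''\phi+\lambda v_Y$ solves \eqref{ode} up to the error $\lambda^2v_Y$. Let $V=V_Y(\lambda)$ be the solution with the same Cauchy data at $0$. It has the required expansion. With $y:=\phi V'-\phi'V$ and $w:=V''+qV$, the polynomial $Y$ is recovered from
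\[
\lambda Y(u_-)=y(0)\,,\qquad \lambda Y'(u_-)=w(0)\,,\qquad Y''=-V'(0)/\phi'(0)\,.
\]
Now $w'=-\lambda V$ and $y'=\phi w$, so that $(y-(\uu-u_-)w)'=\lambda(\uu-u_-)V$. The polynomial $\widetilde Y=\widetilde M(\lambda)Y$ attached to $V(\cdot+1)$ is therefore given by
\[
\widetilde Y(u_-)=Y(u_-)+\int_0^1(\uu-u_-)V\,,\qquad \widetilde Y'(u_-)=Y'(u_-)-\int_0^1V\,,\qquad \widetilde Y''=-\frac{V'(1)}{\phi'(0)}\,.
\]
Insert the expansion of $V$ and use \eqref{vY} and \eqref{ibp}. The term of order zero is $Y$. The terms of order $\lambda$ are respectively $\frac12\ell((u-u_-)^2Y)$, $-\ell((u-u_-)Y)$ and $\ell(Y)$, in agreement with \eqref{def-A}.
\end{proof}

In particular $D(0,z)=(z-1)^3$. For small $\lambda$ the multipliers are $e^{\kappa_j(\lambda)}$, where the $\kappa_j$ are the eigenvalues of $\log\widetilde M(\lambda)$. They are convergent Puiseux series, and
\begin{equation}\label{low}
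\kappa_j(\lambda)=\lambda\,(\sigma_j+o(1))\,,\qquad D(i\xi\theta,e^{i\xi})=(i\xi)^3\big(\det(\mathrm{Id}-\theta A)+\cO(\xi)\big)\,,
\end{equation}
where the $\sigma_j$ are the eigenvalues of $A$, and the second expansion is locally uniform in $\theta\in\C$. If the $\sigma_j$ are real and distinct, the $\kappa_j$ are holomorphic at $0$. They are then odd and real on $\R$, since $-\kappa_j(-\lambda)$ and $\overline{\kappa_j(\bar\lambda)}$ are branches with the same slope as $\kappa_j$.

For large $\lambda$ we only need rough and classical asymptotics; see \cite{BK1} for finer ones. We set
\[
\omega:=e^{2i\pi/3}\,,\qquad k_N:=(2N+1)\pi/\sqrt3\,,\qquad \Lambda_N:=k_N^3\,.
\]

\begin{lem}\label{l:high}
If $N$ is large, $|k|=k_N$ and $\lambda=-k^3$, then the multipliers are simple and satisfy
\[
z_j=e^{\omega^jk}\big(1+\cO(N^{-1})\big)\,,\qquad \frac{1}{z_j}\frac{\mathrm dz_j}{\mathrm d\lambda}=\cO(N^{-2})\,,
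\]
uniformly for $q$ bounded in $L^\infty$. Moreover $\rho$ has exactly $4N+2$ zeros in $\{|\lambda|<\Lambda_N\}$.
\end{lem}

\begin{proof}
For $\lambda\neq0$, setting $w=v''+qv$ turns \eqref{ode} into the equivalent equation $w'''+qw'=k^3w$. The vector $W=(w,w'/k,w''/k^2)$ solves $W'=(kC+\cO(|k|^{-1}))W$, where $C$ is a cyclic permutation matrix. Let $e_j:=e^{\omega^jk}$. As $C$ is normal, Gr\"onwall's lemma gives $|a(\lambda)-\sum_je_j|\lesssim|k|^{-1}\max_j|e_j|$. Likewise $|a(-\lambda)-\sum_je_j^{-1}|\lesssim|k|^{-1}\max_j|e_j|^{-1}$. Since $e_1e_2e_3=1$, we deduce
\[
\Big|D(\lambda,z)-\prod_j(z-e_j)\Big|\lesssim|k|^{-1}\prod_j\max(|z|,|e_j|)\,.
\]
On the annulus $||k|-k_N|\leq1$ the numbers $(\omega^i-\omega^j)k$, $i\neq j$, are at distance at least $\pi-\sqrt3$ from $2i\pi\Z$. Hence $|e_i-e_j|\gtrsim\max(|e_i|,|e_j|)$ there. Rouch\'e's theorem on the circles $|z-e_j|=C_0|e_j|/|k|$, with $C_0$ large, gives the first estimate on the annulus. Cauchy's inequality then gives the second one for $|k|=k_N$.

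It follows that $\rho=\rho_0(1+o(1))$ on $|\lambda|=\Lambda_N$, where $\rho_0:=\prod_{i<j}(e_i-e_j)^2$ is entire in $\lambda$. Each $e_i-e_j$ has $2N+1$ zeros in $|k|<k_N$. So $\rho_0$ has $6(2N+1)$ zeros in the variable $k$, and $4N+2$ in the variable $\lambda$.
\end{proof}

\section{Spectral stability -- proof of Theorem \ref{thm1}}\label{s:spec}

\subsection*{Co-periodic perturbations}

Let $\cH[v]:=\int_0^1(|v'|^2-q|v|^2)$. If $L_\xi v=\lambda v$, then $\langle Hv,\p_xHv\rangle$ is purely imaginary, so that
\begin{equation}\label{null}
\Re(\lambda)\,\cH[v]=0\,.
\end{equation}
The first part of the next lemma is a form of the criteria of \cite{BJK,BMR1}. The second part rests on a self-adjoint reduction that is familiar for ground states of Schr\"odinger equations.

\begin{lem}\label{l:coper}
Assume that $\cB|_{\Pol}$ is non-degenerate. If its signature is $(2,1)$, then the spectrum of $L_0$ is purely imaginary. Otherwise $L_0$ has a positive eigenvalue.
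\end{lem}

\begin{proof}
On odd periodic functions, $\cH[v]=\int_0^1\phi^2|(v/\phi)'|^2\geq0$, with equality only for multiples of $\phi$. Let $\mathcal E$ be the space of real even periodic $H^1$ functions orthogonal to $1$ and $\uu$. By Lemma~\ref{l:var}, the smooth elements of $\mathcal E$ are the $v_Y$ with $Y$ in $\Pol^\perp$, the $\cB$-orthogonal of $\Pol$ in $\sS$. For such $Y$,
\[
\cH[v_Y]=-\int_0^1Y'(\uu)\,v_Y=-\cB(Y,Y)\,.
\]

By \eqref{neg}, $\cB$ is negative definite on the codimension-two subspace $\{Y(u_\pm)=0\}$. Thus a subspace of $\sS$ on which $\cB\geq0$ has dimension at most two. On the other hand, there is a plane on which $\cB$ is positive definite. Indeed, let $Y_\eps$ be cut-off functions with values in $[0,1]$, equal to $1$ near $u_+$, whose supports shrink to $\{u_+\}$. Applying \eqref{neg} to $Y_{\eps_0}^2-Y_\eps^2$ shows that $\ell(Y_\eps^2)\to+\infty$ as $\eps\to0$. The same holds at $u_-$. Since $\sS=\Pol\oplus\Pol^\perp$, we conclude that $\cB$ is negative definite on $\Pol^\perp$ if the signature is $(2,1)$, and takes a positive value on $\Pol^\perp$ otherwise.

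Consider the first case, and assume that $L_0v=\lambda v$ with $\Re\lambda\neq0$. Then $v$ is orthogonal to $1$ and to $\uu$, since $H\phi=0$. By \eqref{null}, $\cH[v]=0$. Splitting $v$ into real and imaginary, even and odd parts, we find that $v$ is a multiple of $\phi$. Hence $\lambda v=0$ and $v=0$.

In the second case $\cH$ takes a negative value on $\mathcal E$. For $v\in\mathcal E$, the function $w:=\int_0^xv$ is odd, periodic and orthogonal to $\phi$. So $Hz=w$ has a unique odd periodic solution $z$ orthogonal to $\phi$, and $\cK[v]:=\langle z,w\rangle$ is equivalent to $\|v\|_{H^{-2}}^2$. By interpolation $\cH+C\cK$ is coercive in $H^1$ for large $C$. Therefore $\cH$ reaches its minimum on $\{v\in\mathcal E:\cK[v]=1\}$, and this minimum is $-\lambda^2$ for some $\lambda>0$. The Euler--Lagrange equation, once differentiated, reads $L_0v=\lambda^2z+b\,\phi$ with $b\in\R$. Thus $L_0^2v=\lambda^2v$. One of $\pm\lambda$ is an eigenvalue of $L_0$, hence both are.
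\end{proof}

\subsection*{Oscillations along the real axis}

\begin{lem}\label{l:osc}
Assume $\cQ\geq0$. For each $\lambda>0$ there is exactly one multiplier $z_1(\lambda)$ in $(0,1)$, and it is simple. Define the real analytic function
\[
\Delta:=\tfrac12\sqrt{z_1}\,(z_2+z_3)\qquad\text{on }(0,\infty)\,.
\]
For every large $N$, one has $|\Delta(\Lambda_N)|<1$, and there are $0<s_3<s_4<\dots<s_N<\Lambda_N$ such that $(-1)^n\Delta(s_n)\geq1$.
\end{lem}

\begin{proof}
By Lemmas~\ref{l:alg} and~\ref{l:coper}, $D(\lambda,1)\neq0$ for $\lambda>0$. At $\lambda=\Lambda_N$, Lemma~\ref{l:high} provides a multiplier equivalent to $e^{-k_N}$, and two conjugate ones with arguments $\pm(N+\frac12)\pi+o(1)$. So $D(\lambda,1)>0$ for all $\lambda>0$, and $\Delta(\Lambda_N)=o(1)$. Since $D(\lambda,0)=-1$, the number of multipliers in $(0,1)$, with multiplicity, is odd. It is not three, because their product is one.

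We now deform the wave. For $\tau\in[0,1]$ define $h_\tau$ by
\[
h_\tau^{-3/2}=b_\tau\,\big((1-\tau)\,h^{-3/2}+\tau\big)\,,
\]
where $b_\tau>0$ is chosen so that the period remains equal to one. By linearity and \eqref{concave}, the corresponding quartic is nonnegative for each $\tau$. So $z_1$ and $\Delta$ are defined and continuous on $(0,\infty)\times[0,1]$. As $\lambda\to0$ all multipliers tend to $1$, uniformly in $\tau$. We may thus fix $\lambda_0>0$ such that $\Delta>0$ on $(0,\lambda_0]\times[0,1]$. We take $N$ so large that $|\Delta(\Lambda_N,\tau)|<1$ for all $\tau$.

The range of $M-z_1$ is a real plane, invariant under $M$, that depends continuously on $(\lambda,\tau)$. For $\tau=1$ we have $q\equiv4\pi^2$. Writing $\lambda=8\varrho^3+8\pi^2\varrho$ and $\theta=\sqrt{4\pi^2+3\varrho^2}$, one finds that $z_1=e^{-2\varrho}$ and that the plane has the basis $(e^{\varrho x}\cos\theta x,-e^{\varrho x}\sin\theta x)$. The rectangle $[\lambda_0,\Lambda_N]\times[0,1]$ retracts on its side $\tau=1$, so this basis extends continuously to the rectangle. Let $T\in SL_2(\R)$ be the matrix of $\sqrt{z_1}\,M$ in this basis, and set
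\[
Z:=\tfrac12(T_{11}+T_{22})+\tfrac i2(T_{21}-T_{12})\,.
\]
Then
\[
\Re Z=\Delta\,,\qquad |Z|^2=1+\tfrac14(T_{11}-T_{22})^2+\tfrac14(T_{12}+T_{21})^2\geq1\,.
\]
For $\tau=1$, $Z=e^{i\theta}$. Let $\vartheta$ be the continuous argument of $Z$ on the rectangle that equals $\theta$ for $\tau=1$.

On the side $\lambda=\lambda_0$ we have $\Re Z>0$, and $\vartheta(\lambda_0,1)\in(2\pi,\frac52\pi)$. Hence $\vartheta(\lambda_0,0)<\frac52\pi$. On the side $\lambda=\Lambda_N$ we have $|\Re Z|<1\leq|Z|$, so $Z$ is not real there, and $\vartheta(\Lambda_N,1)=(N+\frac12)\pi+o(1)$. Hence $\vartheta(\Lambda_N,0)>N\pi$. For $3\leq n\leq N$ let $s_n$ be the first $\lambda\geq\lambda_0$ such that $\vartheta(\lambda,0)=n\pi$. There $(-1)^n\Delta=|Z|\geq1$.
\end{proof}

\subsection*{Counting group velocities}

For $\sigma\in\R\setminus\{0\}$ we set, with primes denoting derivatives in $\lambda$,
\begin{equation}\label{def-P}
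P_\sigma(\lambda):=\rho(\lambda)\prod_{j=1}^3\Big(\sigma-\frac{z_j'}{z_j}\Big)=-\prod_{j=1}^3\big(\sigma z\,\p_zD+\p_\lambda D\big)(\lambda,z_j)\,,\qquad P_\infty:=\rho\,.
\end{equation}
The last product is a symmetric polynomial in the $z_j$, so $P_\sigma$ is entire. The first one shows that $P_\sigma$ is even. If $\cQ$ is positive definite then, by Lemma~\ref{l:alg} and \eqref{low}, $\rho$ vanishes to order exactly six at $0$ and the $z_j$ are holomorphic there. Hence
\[
P_\sigma(\lambda)=\lambda^6\,\Pi_\sigma(\lambda^2)
\]
with $\Pi_\sigma$ entire. The following is the key step.

\begin{prop}\label{p:count}
Assume that $\cQ$ is positive definite, and let $\sigma\in(\R\setminus\{0\})\cup\{\infty\}$. Then $\Pi_\sigma$ has at most one zero in $\C\setminus(0,\infty)$, counted with multiplicity. If $\sigma\in(\sigma_1,0)$, it has none.
\end{prop}

\begin{proof}
Fix $\sigma$ and let $N$ be large. If $\sigma\neq\infty$, Lemma~\ref{l:high} gives $P_\sigma=\sigma^3\rho\,(1+o(1))$ on $|\lambda|=\Lambda_N$. In all cases $P_\sigma$ has $4N+2$ zeros in $|\lambda|<\Lambda_N$. Thus
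\begin{equation}\label{total}
\Pi_\sigma\text{ has exactly $2N-2$ zeros in the disc of radius }\Lambda_N^2\,.
\end{equation}

For $\lambda>0$ let $\kappa_1:=\log z_1$, which is consistent with \eqref{low} since $\sigma_1<0$. The two other multipliers are $z_1^{-1/2}\zeta^{\pm1}$, with $\zeta+\zeta^{-1}=2\Delta$. Therefore $(z_2-z_3)^2=4z_1^{-1}(\Delta^2-1)$ and $(\zeta'/\zeta)^2=(\Delta')^2/(\Delta^2-1)$. With the positive analytic function $B:=4z_1^{-1}(\p_zD(\lambda,z_1))^2$ we obtain
\[
P_\sigma=B\,(\sigma-\kappa_1')\,G_\sigma\,,\qquad G_\sigma:=(\Delta^2-1)\big(\sigma+\tfrac12\kappa_1'\big)^2-(\Delta')^2\,,
\]
and $P_\infty=B\,G_\infty$ with $G_\infty:=\Delta^2-1$.

For small $\lambda>0$, $\Delta=\cosh(\frac12(\kappa_2-\kappa_3))$. Since $\sigma_2\neq\sigma_3$, we have $\Delta(0^+)=1$ and $\Delta>1$ for small $\lambda>0$. We add to the points of Lemma~\ref{l:osc} a point $s_2<s_3$ with $\Delta(s_2)>1$, and we set $s_{N+1}:=\Lambda_N$. For $2\leq n\leq N$ choose $t_n\in(s_n,s_{n+1})$ such that $|\Delta(t_n)|<1$ and $\Delta'(t_n)\neq0$. This is possible because $\Delta$ is analytic and not constant. Then $G_\sigma(t_n)<0$.

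Set $t_1:=0$. For $2\leq n\leq N$, the maximum of $(-1)^n\Delta$ on $[t_{n-1},t_n]$ is at least $1$ and is reached at an interior point. At that point $\Delta'=0$, so $G_\sigma\geq0$. It follows that $G_\sigma$ has at least one zero in $(0,t_2)$, and at least two zeros, with multiplicity, in each $(t_{n-1},t_n)$, $3\leq n\leq N$. This accounts for $2N-3$ zeros of $\Pi_\sigma$ in $(0,\Lambda_N^2)$.

If $\sigma\in(\sigma_1,0)$, the factor $\sigma-\kappa_1'$ provides one more, because $\kappa_1'(0)=\sigma_1$ and $\kappa_1'(\Lambda_N)\to0$. We conclude by comparing with \eqref{total} and letting $N\to\infty$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm1}}

The equivalences that involve only $\cQ$, $A$ and $\nabla^2\Theta$ are contained in Lemma~\ref{l:alg}. In Steps 1 to 3 we assume that $\cQ$ is positive definite and prove dispersive spectral stability.

\smallskip
\noindent\emph{Step 1. The origin.}
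We know that $0$ is an eigenvalue only for $\xi=0$. It is triple since $D(\lambda,1)=-\lambda^3\det A+\cO(\lambda^4)$. Near $(\lambda,\xi)=(0,0)$ the spectrum is given by the three equations $\kappa_j(\lambda)=i\xi$. The $\kappa_j$ are odd and real, with distinct nonzero slopes $\sigma_j$. So the three curves are analytic, lie on $i\R$ and have distinct derivatives $i/\sigma_j$. If $\kappa_j'''(0)$ were zero, then $\sigma_j-\kappa_j'(\lambda)=\cO(\lambda^4)$, and $0$ would be a multiple zero of $\Pi_{\sigma_j}$. Proposition~\ref{p:count} excludes this. Hence the three curves have nonzero third derivatives.

\smallskip
\noindent\emph{Step 2. Nonzero imaginary eigenvalues.}
Let $D(\lambda_0,z_0)=0$ with $\lambda_0\in i\R\setminus\{0\}$ and $|z_0|=1$. Note that $\lambda_0^2<0$.

Assume first that $z_0$ is a simple multiplier, and continue it as $e^{\kappa(\lambda)}$ near $\lambda_0$. By the symmetry $(\lambda,z)\mapsto(-\bar\lambda,1/\bar z)$, $\kappa$ is purely imaginary on $i\R$. So $\sigma_0:=\kappa'(\lambda_0)$ is real. By \eqref{def-P}, near $\lambda_0$ each $P_\sigma$, $\sigma\neq\infty$, is the product of $\sigma-\kappa'$ and a holomorphic function.

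Suppose that $\sigma_0=0$. The function $\kappa'$ does not vanish identically, since $D(\cdot,z_0)\not\equiv0$. By the open mapping theorem it takes some value $\sigma\in(\sigma_1,0)$ at a non-real point near $\lambda_0$. This contradicts Proposition~\ref{p:count}. Thus $\sigma_0\neq0$ and the eigenvalue is simple. Moreover $\kappa''(\lambda_0)\neq0$, for otherwise $\lambda_0^2$ would be a multiple zero of $\Pi_{\sigma_0}$. The spectral curve $\kappa(\lambda(\xi))=i\xi$ therefore satisfies $\lambda''=\kappa''/(\kappa')^3\neq0$.

Assume now that $z_0$ is a multiple multiplier. By Proposition~\ref{p:count} with $\sigma=\infty$, the zero $\lambda_0$ of $\rho$ is simple. At a triple root the discriminant of a holomorphic family of cubics vanishes at least to second order, so $z_0$ is double. Near $\lambda_0$ we may then write
\[
D(\lambda,z)=(z-\tilde z(\lambda))\big((z-m(\lambda))^2-d(\lambda)\big)
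\]
with holomorphic $\tilde z,m,d$ such that $\tilde z(\lambda_0)\neq z_0=m(\lambda_0)$, $d(\lambda_0)=0$ and $d'(\lambda_0)\neq0$. The eigenvalue is again simple, and along the spectral curve $\lambda-\lambda_0\sim(e^{i\xi}-z_0)^2/d'(\lambda_0)$. So $\lambda''\neq0$ in this case too.

\smallskip
\noindent\emph{Step 3. There is no other spectrum.}
Let $\mathcal U$ be the set of $\xi\in\R/2\pi\Z$ such that $L_\xi$ has an eigenvalue outside $i\R$. It is open by Hurwitz's theorem, and $0\notin\mathcal U$ by Lemmas~\ref{l:alg} and~\ref{l:coper}. It suffices to show that $\mathcal U$ is closed.

If $L_\xi v=\lambda v$ with $v\neq0$ and $\Re\lambda\neq0$, then \eqref{null} gives $\|v\|_{H^1}\lesssim\|v\|_{L^2}$. Since $\|v\|_{L^2}^4\leq\|v\|_{H^1}^3\|v\|_{H^{-3}}$, we get $\|v\|_{L^2}\lesssim\|v\|_{H^{-3}}$. The equation gives $|\lambda|\,\|v\|_{H^{-3}}\lesssim\|v\|_{L^2}$. So these eigenvalues are bounded, uniformly in $\xi$.

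Now let $\xi_n\to\xi$, and let $\lambda_n\notin i\R$ be an eigenvalue of $L_{\xi_n}$. We may assume that $\lambda_n$ converges to an eigenvalue $\lambda$ of $L_\xi$. If $\lambda\in i\R$, the distinct eigenvalues $\lambda_n$ and $-\bar\lambda_n$ both tend to $\lambda$, which is thus multiple. By Step 2, $(\lambda,\xi)=(0,0)$, and this contradicts Step 1. Hence $\xi\in\mathcal U$. So $\mathcal U$ is empty and the wave is dispersively spectrally stable.

\smallskip
\noindent\emph{Step 4. Nonnegative $\cQ$.}
Assume only that $\cQ\geq0$. Pick a positive non-constant affine function $\tilde h$ on $[u_-,u_+]$, and define $h_\eps$ by $h_\eps^{-3/2}=h^{-3/2}+\eps\,\tilde h^{-3/2}$. By \eqref{concave} the quartic of $h_\eps$ is positive definite for $\eps>0$. The corresponding waves are therefore spectrally stable. After rescaling to period one, their functions $D$ converge locally uniformly to that of $h$ as $\eps\to0$. By Hurwitz's theorem the original wave is spectrally stable.

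\smallskip
\noindent\emph{Step 5. The converse statements.}
Assume that the wave is spectrally stable. On a small half-disc $\{\Re\lambda>0,\ |\lambda|<\eps\}$ each $\kappa_j$ is holomorphic, and $\Re\kappa_j$ does not vanish, hence has constant sign. By \eqref{low}, $\kappa_j=b\,\lambda^e(1+o(1))$ for some $b\neq0$ and some rational $e\geq1$. So $\cos(\arg b+e\vartheta)$ does not change sign for $|\vartheta|<\pi/2$. This forces $e=1$ and $b\in\R$, and then $\sigma_j=b$. Thus the eigenvalues of $A$ are real and nonzero. In particular $\cB|_{\Pol}$ is non-degenerate, and by Lemma~\ref{l:coper} its signature is $(2,1)$. Lemma~\ref{l:alg} yields $\cQ\geq0$.

By \eqref{low}, the derivatives of the three spectral curves at the origin are the $i/\sigma_j$. If the wave is dispersively spectrally stable they are distinct, and Lemma~\ref{l:alg}(3) shows that $\cQ$ is definite. \qed

\section{Linear stability -- proof of Theorem \ref{thm2}}\label{s:lin}

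Theorem~1.2 of \cite{ARS} states that a dispersively spectrally stable wave of \eqref{gkdv}, of any amplitude, satisfies \eqref{bounded} for every $s\in\R$, and satisfies \eqref{decay}. By Theorem~\ref{thm1} it applies whenever $\cQ$ is positive definite.

For the converse we assume that \eqref{bounded} holds for some $s$, and we fix an integer $m\geq\max(s,0)$. Up to a change of $C$, the bound extends to complex-valued data.

\subsection*{Reduction to Bloch waves}

Let $\xi\in[-\pi,\pi]$, and let $V_1,V_2$ be eigenfunctions of $L_\xi$, or zero, with eigenvalues $\lambda_1,\lambda_2$. Set $V(t):=e^{\lambda_1t}V_1-e^{\lambda_2t}V_2$. Let $\chi\in C_c^\infty((0,1))$ satisfy $\int\chi\phi=0$. We claim that for all $t\in\R$ and $b\in\C$,
\begin{equation}\label{fiber}
\Big|\int_0^1\chi\,V(t)\Big|\leq C_\chi\,\big(|b\,\xi|+\|V(0)-b\,\phi\|_{C^m([0,1])}\big)\,,
\end{equation}
with $C_\chi$ independent of $\xi$, $V_1$, $V_2$, $t$ and $b$.

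To prove this, write $\chi\phi=\Xi'$ with $\Xi\in C_c^\infty((0,1))$. If $v=w+\psi\phi$, then
\[
\int\chi(\cdot-n)\,v=\int\chi(\cdot-n)\,w-\int\Xi(\cdot-n)\,\p_x\psi\,,\qquad n\in\Z\,.
\]
Therefore
\begin{equation}\label{sample}
\Big(\sum_{n\in\Z}\Big|\int\chi(\cdot-n)\,v\Big|^2\Big)^{1/2}\lesssim N_{H^s}(v)\,.
\end{equation}
Fix $\eta\in C_c^\infty(\R)$ with $\|\eta\|_{L^2}=1$, and set $\eta_\eps:=\sqrt\eps\,\eta(\eps\,\cdot)$. The function $\eta_\eps V(t)$ solves the linearized equation up to an error $\cO(\eps)$ in $H^m$, locally uniformly in time. By Duhamel's formula, for fixed $t$,
\[
S_\cL(t)(\eta_\eps V(0))=\eta_\eps V(t)+\cO(\eps)\quad\text{in }H^m\,.
\]
For this function the left-hand side of \eqref{sample} tends to $|\int_0^1\chi V(t)|$ as $\eps\to0$. On the other hand, choosing $\psi=b\,\eta_\eps\,e^{i\xi x}$ in the definition of $N_{H^s}$ gives
\[
\limsup_{\eps\to0}N_{H^s}(\eta_\eps V(0))\lesssim|b\,\xi|+\|V(0)-b\,e^{i\xi x}\phi\|_{C^m([0,1])}\lesssim|b\,\xi|+\|V(0)-b\,\phi\|_{C^m([0,1])}\,.
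\]
Together with \eqref{bounded}, this proves \eqref{fiber}.

\subsection*{End of the proof}

An eigenfunction $V_1$ with $\Re\lambda_1>0$ is not a multiple of $\phi$ on $(0,1)$, so we could choose $\chi$ with $\int\chi V_1\neq0$. This contradicts \eqref{fiber} with $V_2=0$ and $t\to+\infty$. Hence the wave is spectrally stable, and $\cQ\geq0$ by Theorem~\ref{thm1}.

Suppose that $\cQ$ is not definite. By Lemma~\ref{l:alg}, $A$ has a double eigenvalue $\sigma>0$, whose eigenspace is spanned by a single polynomial $Y_*$. By \eqref{low}, for small $\xi>0$ the operator $L_\xi$ has two eigenvalues
\[
\lambda_j=i\xi\,(\sigma^{-1}+o(1))\,,\qquad j=1,2\,,
\]
and they are purely imaginary. They are also distinct. Indeed, for small $\lambda\neq0$ we have $\rho(\lambda)\neq0$, and differentiating the Puiseux series shows that the $\kappa_j'(\lambda)$ are close to the nonzero numbers $\sigma_j$. So $\p_\lambda D\neq0$ at the corresponding zeros of $D$.

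Let $Y_j$ be eigenvectors of $\widetilde M(\lambda_j)$ for the eigenvalue $e^{i\xi}$. By Lemma~\ref{l:low}, $(A-\sigma)Y_j=o(|Y_j|)$ as $\xi\to0$. We may thus normalize them so that $Y_j\to Y_*$. The eigenfunctions $V_j:=\lambda_j^{-1}V_{Y_j}(\lambda_j)$ satisfy
\[
V_j=-\lambda_j^{-1}Y_j''\,\phi+v_{Y_*}+o(1)\quad\text{in }C^m([0,1])\,.
\]
With $b:=\lambda_2^{-1}Y_2''-\lambda_1^{-1}Y_1''$, the right-hand side of \eqref{fiber} tends to zero as $\xi\to0$. At time $t=\pi/|\lambda_1-\lambda_2|$ the left-hand side equals $|\int\chi\,(V_1+V_2)|$, which tends to $2|\int\chi\,v_{Y_*}|$. Since $Y_*\neq0$, the function $v_{Y_*}$ is not a multiple of $\phi$ on $(0,1)$, and we may choose $\chi$ so that this limit is not zero. This contradiction shows that $\cQ$ is positive definite. \qed

\appendix

\section{The sign of the quartic form}\label{s:sign}

We prove Corollary~\ref{cor}. In terms of divided differences, $h(u)=-p[u_-,u_+,u]$. We shall also use the identity $4h^{3/2}(\sqrt h)''=2hh''-(h')^2$.

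\subsection*{Concavity}

The first assertion of (1) was deduced from \eqref{concave}. We have $h''(u)=-2p[u_-,u_+,u,u,u]=\frac16f'''(\zeta)$ for some $\zeta\in[u_-,u_+]$. So if $f'''\leq0$, then $h''\leq0$ and $(\sqrt h)''\leq0$. The latter vanishes identically only if $h$ is constant, that is, only if $f$ is affine on $[u_-,u_+]$. If $p$ has degree three or four and real simple roots, then $h=h_0+h_1u+h_2u^2$ with $2hh''-(h')^2=4h_0h_2-h_1^2<0$.

\subsection*{Small amplitude}

As $(u_-,u_+,c)\to(u_0,u_0,c_0)$, the functions $h$, $h'$ and $h''$ converge, uniformly on $[u_-,u_+]$, to $f'(u_0)-c_0$, $\frac13f''(u_0)$ and $\frac16f'''(u_0)$. Thus $2hh''-(h')^2\to-\Delta_{BF}/9$. If $\Delta_{BF}>0$, then (1) applies. If $\Delta_{BF}<0$, take for $l$ the tangent line to $\sqrt h$ at $u_-$. For small amplitudes \eqref{concave} is then negative on $[u_-,u_+]$, and $\cQ$ takes a negative value.

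\subsection*{Long waves}

Changing $u$ into $-u$ if necessary, we assume that $u_*<u^*$. In the limit under consideration, $p$ converges smoothly to the function $p_*$ of the solitary wave. This function has a non-degenerate double zero at $u_*$ and a simple zero at $u^*$. So $p$ has a zero $u_--\eps$ with $\eps\to0^+$. With $y:=u-u_-$ we write $p=y\,(y+\eps)\,G(y)$, where $G$ converges smoothly.

Let $\chi(y)$ be a fixed cut-off function, equal to $1$ near $0$ and vanishing for $y\geq(u^*-u_*)/2$. Set $\Gamma:=\chi G^{-3/2}$, so that $\Gamma(0)$ has a positive limit. The quantities $\ell((1-\chi)y^j)$ converge, since they only involve a simple turning point. By \eqref{neg} and \eqref{fp},
\begin{gather*}
\ell(\chi y^j)=-2\int_0^\infty\frac{y^{j-3/2}\,\Gamma(y)}{(y+\eps)^{3/2}}\dd y\qquad(j\geq1)\,,\\
\ell(\chi)=-4\int_0^\infty y^{-1/2}\,\p_y\Big(\frac{\Gamma(y)}{(y+\eps)^{3/2}}\Big)\dd y\,.
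\end{gather*}
It follows that
\[
\ell(1)=8\,\Gamma(0)\,\eps^{-2}+\cO(\eps^{-1})\,,\qquad \ell(y)=\cO(\eps^{-1})\,,\qquad \ell(y^2)=\cO(|\log\eps|)\,,\qquad \ell(y^3)=\cO(1)\,,
\]
and that $\ell(y^4)$ converges to the finite part, at $u^*$, of $-2\int_{u_*}^{u^*}(u-u_*)^4p_*^{-3/2}\dd u$.

This limit is $2K$. Indeed, the function of $U_c$ is $p_c=p_*+(c-c_*)(u-u_*)^2$, and
\[
\int_\R(U_c-u_*)^2\dd x=2\int_{u_*}^{u^*(c)}(u-u_*)^2\,p_c^{-1/2}\dd u\,.
\]
Away from $u^*$ one differentiates under the integral sign. For $g$ supported near $u^*$ one first writes $\int g\,p_c^{-1/2}=-2\int(g/p_c')'\,p_c^{1/2}$. Its derivative in $c$ is $-\int(g\,\p_cp_c/p_c')'\,p_c^{-1/2}$, which is the finite part of $-\frac12\int g\,\p_cp_c\,p_c^{-3/2}$.

Altogether, uniformly in $(\alpha,\beta)\in\R^2$,
\[
\ell\big((\sqrt\eps\,\alpha+\beta y)^4\big)=8\,\Gamma(0)\,\alpha^4+2K\beta^4+o(1)\,(\alpha^4+\beta^4)\,,
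\]
which proves (3). \qed

\end{document}
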